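# Schwarz hypersurfaces in high dimensions and area-minimizing cones without continuous symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct minimal hypersurfaces with only finitely many symmetries in arbitrarily high dimension. Every odd-dimensional round sphere of dimension at least three contains a smooth closed embedded one, which answers a problem of Yau for these spheres. The Schwarz P-hypersurface conjectured by Choe and Hoppe exists and is smooth in every odd dimension, while in even dimensions its symmetries force singular points. We also prove a criterion for a cone to minimize area that needs no curvature information. It produces area-minimizing hypercones with finite symmetry group. It also shows that the largest density of an area-minimizing hypercone in $\mathbb R^d$ has order $\sqrt d$.

## 1. Introduction

Choe and Hoppe [CH] start from the observation that there is no systematic way to construct minimal hypersurfaces in high dimensions. Yau [Y, Problem 32] had asked for "an effective way to construct complete minimal hypersurfaces in $\mathbb R^n$ or $S^n$ with finite topology and without continuous groups of isometries". The main obstacle is regularity: from ambient dimension eight on, variational methods may produce singularities.

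Throughout, the *symmetry group* of a set is the group of ambient isometries preserving it.

### Previous results

**Spheres.** In $S^3$ there are the surfaces of Lawson [L1] and Karcher–Pinkall–Sterling [KPS]. Kapouleas and Zou [KZ] answered Yau's problem in $S^4$ by gluing. They also mention an announced construction by Kapouleas of doublings in all dimensions, which I have not seen in print. Min-max theory with a finite group [Li] guarantees smoothness only up to dimension seven.

**Periodic hypersurfaces.** Pacard [P] constructed higher-dimensional Scherk hypersurfaces. Tkachev [T] found an explicit periodic example in $\mathbb R^4$ with isolated singularities. Choe and Hoppe proposed a P-hypersurface in $\mathbb R^4$ and conjectured that one exists in every dimension [CH, Remark 2].

**Area-minimizing hypercones.** The classical examples are homogeneous or isoparametric [BDG, L2, FK, La]. Cui [C1, C2] and Zhang [Z] recently obtained more, using subcalibrations and Lawlor's curvature criterion. To my knowledge every known example has a symmetry group of positive dimension, and no known family has density of order $\sqrt d$.

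### New results

**Theorem A.** Let $n\ge3$ and $N=n+2$, and view $S^n$ as $\{x\in\mathbb R^N:\sum x_i=0,\ |x|=1\}$.

1. If $n=2m-1$, then $S^n$ contains a closed, connected, embedded, smooth minimal hypersurface $\Sigma$ with finite symmetry group. It is invariant under permutations of the coordinates, and $x\mapsto-x$ exchanges its two sides. It is isotopic to $\{\sum x_i^3=0\}$, and $H_{m-1}(\Sigma)$ is free of rank $2\binom{2m}{m}$.
2. If $n$ is even, the same construction gives a compact set with finite symmetry group. It is a smooth embedded minimal hypersurface except at exactly $\binom N{N/2}$ points.

On $T^N=(\mathbb R/2\pi\mathbb Z)^N$, let $W$ be the group of signed permutations of the coordinates, and let $\sigma(x)=(\pi-x_1,\dots,\pi-x_N)$. These are the symmetries used in [CH].

**Theorem B.** For $N\ge3$ there is a closed $W$-invariant set $A\subset T^N$ with $A\cup\sigma A=T^N$ such that $\Sigma=A\cap\sigma A$ has finite symmetry group and the following holds.

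1. If $N=2m+1$, then $\Sigma$ is a smooth closed embedded minimal hypersurface isotopic to $\{\sum\cos x_i=0\}$. The side $A$ deformation retracts onto the union of the coordinate $m$-tori.
2. If $N$ is even, then $\Sigma$ is a smooth embedded minimal hypersurface except at $\binom N{N/2}$ points. For every closed $W$-invariant $A'$ with $A'\cup\sigma A'=T^N$, the set $A'\cap\sigma A'$ contains these points and is not a $C^1$ hypersurface at any of them.

For odd $N$, the lift of $\Sigma$ is a complete embedded $N$-periodic minimal hypersurface. It is not a cylinder, and it divides $\mathbb R^N$ into two congruent labyrinths. Part 2 also corrects a claim of [CH]; see Remark 4.2.

A symmetry that exchanges the two sides also produces area-minimizing cones. Let $G\subset O(d)$ be finite and let $\chi:G\to\{\pm1\}$ be a surjective homomorphism. Call $E\subset S^{d-1}$ *$\chi$-odd* if, up to null sets, $gE=E$ when $\chi(g)=1$ and $gE=E^c$ when $\chi(g)=-1$.

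**Theorem C.** Suppose there is a Lipschitz map $U:S^{d-1}\to\mathbb R^q$ with
$$|U|=1,\qquad U\circ g=\chi(g)\,U\ \ (g\in G),\qquad |\nabla U|\le\frac{d-1}2\ \text{ a.e.},$$
where $|\nabla U|$ is the Hilbert–Schmidt norm. Then the cone over any $\chi$-odd set of least perimeter is perimeter-minimizing in $\mathbb R^d$, among all compactly supported competitors.

**Theorem D.**

1. There is an area-minimizing hypercone in $\mathbb R^d$ with finite symmetry group for infinitely many $d$, including some $d$ with $8\le d\le22$.
2. Let $\Theta_d$ be the largest density of an area-minimizing boundary cone in $\mathbb R^d$. Then $c\sqrt d\le\Theta_d\le C\sqrt d$ with absolute constants $c,C>0$. More precisely, for even $d\ge6$,
$$\frac{\lfloor d/5\rfloor}{\pi}\,\frac{|S^{d-1}|}{|S^{d-2}|}\ \le\ \Theta_d\ \le\ \frac{d-1}{2}\,\frac{|S^{d-1}|}{|S^{d-2}|}.$$

The upper bound is the classical comparison with a sphere. The new point is that its order is attained.

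I do not obtain smooth examples in even-dimensional spheres, and I do not determine the singular sets of the cones in Theorem D.

### Method

For Theorems A and B we take limits of fixed points of the Merriman–Bence–Osher thresholding scheme [MBO], in the variational form of Esedoḡlu–Otto [EO]. We work in a class of functions that are monotone along many Killing fields. Monotonicity preserved by heat flow is familiar from the hot spots problem [AB]. Here it yields Lipschitz bounds, and hence regularity in every dimension.

Theorem C is an analogue, for calibrations, of the IMS localization formula for Schrödinger operators [CFKS, §3.1]. Sections 5 and 6 are independent of Sections 2–4.

## 2. A class of monotone functions

We treat two cases together.

**(S)** Here $N\ge5$ and $M=\{x\in\mathbb R^N:\sum x_i=0,\ |x|=1\}$. The group $W=S_N$ permutes the coordinates, $\sigma(x)=-x$, and $f=\sum x_i^3$. For a nonempty proper subset $I\subset\{1,\dots,N\}$, let $p_I\in M$ be the point whose coordinates take one positive value on $I$ and one negative value off $I$.

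**(T)** Here $N\ge3$ and $M=T^N$, with $W$ and $\sigma$ as in Theorem B, and $f=\sum\cos x_i$. For any subset $I$, let $p_I$ have coordinates $\pi$ on $I$ and $0$ off $I$.

Call the points $p_I$ *vertices*, and let $V$ be the set of vertices. In both cases:

- $V$ is the critical set of $f$;
- $\sigma p_I=p_{I^c}$;
- $f(p_I)$ has the sign of $N-2|I|$.

In case (S), the first fact holds because the Lagrange condition makes all the $x_i$ roots of one quadratic.

Let $\mathcal K$ be the set of smooth $W$-invariant functions $v$ on $M$ with $v\circ\sigma=-v$ that satisfy the following inequalities.

In case (S), for distinct $i,j,k$, consider the Killing field
$$X_{ijk}=(x_j-x_k)\partial_i+(x_k-x_i)\partial_j+(x_i-x_j)\partial_k$$
of $M$. We require
$$X_{ijk}v\ge0\quad\text{on }\{x_i\ge x_j\ge x_k\}.\tag{1}$$

In case (T), put $a_i=-\partial_iv$. We require
$$a_i\ge0\quad\text{on }\{0\le x_i\le\pi\},\tag{2}$$
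$$x_ja_i-x_ia_j\ge0,\qquad(\pi-x_i)a_j-(\pi-x_j)a_i\ge0\quad\text{on }\{0\le x_i\le x_j\le\pi\}.\tag{3}$$

The class $\mathcal K$ is a convex cone. It is preserved by $v\mapsto\psi(v)$ whenever $\psi$ is smooth, odd and increasing.

It also contains $f$. In case (S) this follows from
$$X_{ijk}f=3(x_i-x_j)(x_i-x_k)(x_j-x_k).$$
In case (T) it follows because $\sin t/t$ decreases and $\sin t/(\pi-t)$ increases on $(0,\pi)$.

**Lemma 2.1.** $e^{t\Delta}\mathcal K\subset\mathcal K$ for all $t>0$.

*Proof.* Heat flow preserves the symmetries. Each expression in (1)–(3) is a derivative along a local Killing field, so it solves the heat equation on the indicated domain. By the maximum principle it suffices to check its sign on the boundary of that domain.

The field $X_{ijk}$ changes sign under each transposition of $i,j,k$. So $X_{ijk}v$ vanishes on the boundary in (1).

By reflection symmetry, $a_i=0$ where $x_i\in\{0,\pi\}$. So (2) is preserved.

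The two expressions in (3) equal $(0,0)$ where $x_i=x_j$. They equal $(0,\pi a_j)$ where $x_i=0$, and $(\pi a_i,0)$ where $x_j=\pi$. These values are nonnegative by (2). ∎

**Lemma 2.2.** Every $p\in M\setminus V$ has a neighbourhood on which there are a nonvanishing Killing field $Z$ and a constant $C$ such that
$$|\nabla v|\le C\,Zv,\qquad|\nabla v|\le C\langle\nabla f,\nabla v\rangle\qquad\text{for all }v\in\mathcal K.\tag{4}$$

*Proof.* (S) The coordinates of $p$ take at least three values. Let $\mathcal T$ be the set of triples $(i,j,k)$ with $p_i>p_j>p_k$.

We claim that the vectors $X_{ijk}(p)$ with $(i,j,k)\in\mathcal T$ span $T_pM$. Suppose $w\in T_pM$ is orthogonal to all of them. Then the planar points $(p_i,w_i),(p_j,w_j),(p_k,w_k)$ are collinear for each triple in $\mathcal T$. Fix one triple. Any coordinate $p_l$ differs from at least two of its three values, so $(p_l,w_l)$ lies on the same line. Thus $w$ is a combination of $(1,\dots,1)$ and $p$, and so $w=0$.

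Put $Z=\sum_{\mathcal T}X_{ijk}$. Near $p$ every term of $Zv$ is nonnegative, so the spanning property gives the first inequality in (4).

Up to sign, $X_{ijk}v$ is a $3\times3$ minor of the matrix with rows $(1,\dots,1)$, $x$ and $\nabla v$. The Cauchy–Binet formula gives
$$N\langle\nabla f,\nabla v\rangle=\sum_{i<j<k}(X_{ijk}f)(X_{ijk}v).$$
Every term is nonnegative by (1). For triples in $\mathcal T$, the factor $X_{ijk}f$ has a positive lower bound near $p$. This gives the second inequality.

(T) By symmetry we may assume $0<p_j<\pi$ for some $j$. Work in a region where $\delta\le x_j\le\pi-\delta$, and put $Z=-\partial_j$. Reflecting the other coordinates changes no term of (4), so assume $x\in[0,\pi]^N$. By (2) and (3),
$$0\le a_i\le(\pi/\delta)\,a_j\quad\text{for all }i.$$
Also $Zv=a_j$ and $\langle\nabla f,\nabla v\rangle=\sum a_i\sin x_i\ge a_j\sin\delta$. This proves (4).

In both cases, taking $v=f$ shows that $Z\ne0$ near $p$. ∎

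Suppose $j\notin I$ and both $p_I$ and $p_{I\cup\{j\}}$ are vertices. Let $K$ be the complement of $I\cup\{j\}$. The two vertices are joined by an open *edge* $\Gamma$.

- In case (T), $\Gamma$ is obtained by moving $x_j$ from $0$ to $\pi$.
- In case (S), $\Gamma$ consists of the points that are constant on $I$ and on $K$ and satisfy $x_i>x_j>x_k$ for $i\in I$, $k\in K$.

By symmetry $\nabla f$ is tangent to $\Gamma$. So $\Gamma$ is a trajectory of $-\nabla f$ running from $p_I$ to $p_{I\cup\{j\}}$.

**Lemma 2.3.** Let $q\in\Gamma$ be sufficiently close to $p_I$. For any sequence $x^\ell\to p_I$ there is a sequence $y^\ell\to q$ such that, for large $\ell$,
$$v(y^\ell)\le v(x^\ell)\quad\text{for all }v\in\mathcal K.$$

*Proof.* (T) Reflect $x^\ell$ into $[0,\pi]^N$, increase its $j$th coordinate, and use (2).

(S) After permuting the coordinates outside $I$, we may assume that $x^\ell$ lies in
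$$R=\{x_i\ge x_j\ge x_k\text{ for all }i\in I,\ k\in K\}.$$
Put $Y=-\sum_{i\in I,\,k\in K}X_{ijk}$. By (1), $Yv\le0$ on $R$.

Near $p_I$ we have $x_i>x_j$ and $Y(x_j-x_k)>0$ for all $i\in I$ and $k\in K$. So for a short fixed time, the flow of $Y$ keeps the points of $R$ near $p_I$ inside $R$.

The field $Y$ is invariant under permutations of $I$ and of $K$, so its flow moves $p_I$ along $\Gamma$. Let $y^\ell$ be the image of $x^\ell$ at the time when $p_I$ reaches $q$. ∎

## 3. Construction and regularity

**Lemma 3.1.** For each $h>0$ there is a nonzero real-analytic $v_h\in\mathcal K$ with
$$v_h=e^{h\Delta}(\operatorname{sign}v_h).$$

*Proof.* Let $\mathcal U$ be the $L^2$-closure of $\{u\in\mathcal K:|u|\le1\}$. It is convex and weakly compact.

The operator $e^{h\Delta}$ maps $L^2$ continuously into $C^\infty$, so Lemma 2.1 gives $e^{h\Delta}\mathcal U\subset\mathcal K$. Conversely, if $v\in\mathcal K$, then
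$$\operatorname{sign}v=\lim_{\beta\to\infty}\tanh(\beta v)\in\mathcal U.$$

The functional $\langle u,e^{h\Delta}u\rangle$ is weakly continuous, so it attains its maximum at some $u\in\mathcal U$. The maximum is positive because $\mathcal U$ contains a positive multiple of $f$. Hence $v=e^{h\Delta}u$ is a nonzero element of $\mathcal K$. It is analytic, so its zero set is null.

Varying $u$ along the segment towards $\operatorname{sign}v$ gives $\int|v|\le\int uv$. Since $|u|\le1$, it follows that $u=\operatorname{sign}v$ almost everywhere. ∎

Choose a sequence $h\to0$ along which the sets $\{v_h\ge0\}$ converge in the Hausdorff distance to a closed set $A$. The sets $\{v_h\le0\}$ then converge to $B=\sigma A$. Both limits are $W$-invariant, and $A\cup B=M$. Put
$$\Sigma=A\cap B.$$
This set is nonempty because $M$ is connected.

**Proposition 3.2.** Near each $p\in\Sigma\setminus V$, the set $\Sigma$ is a smooth embedded minimal hypersurface whose two sides are $A$ and $B$. The field $\nabla f$ is transverse to it and points into $A$.

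*Proof.* **Step 1: $\Sigma$ is a Lipschitz graph.** Choose coordinates $(y,s)$ centred at $p$ with $Z=\partial_s$. By (4), $|D_yv_h|\le L\,\partial_sv_h$ on a box $\{|y|\le r,\ |s|\le2Lr\}$, with $L$ and $r$ independent of $h$.

So $v_h$ is nondecreasing in every direction of the cone $\{s\ge L|y|\}$. It is strictly increasing in the interior directions. Otherwise it would be constant on an open set, which is impossible for a nonzero analytic function with $v_h\circ\sigma=-v_h$.

Since $p\in A\cap B$, there are zeros of $v_h$ tending to $p$. For small $h$, therefore, $v_h$ is positive on the top of the box and negative on the bottom. Hence $v_h$ has the sign of $s-g_h(y)$ for some $L$-Lipschitz function $g_h$.

A subsequence of the $g_h$ converges uniformly to an $L$-Lipschitz function $g$. In the open box, $A=\{s\ge g\}$ and $B=\{s\le g\}$.

**Step 2: $g$ is a viscosity solution.** We use the consistency estimate for thresholding [E, BG]. If a set $D$ has smooth boundary near $q\in\partial D$, then
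$$e^{h\Delta}(1_D-1_{D^c})(q)=-\sqrt{h/\pi}\;H_{\partial D}(q)+O(h).\tag{5}$$
Here $H$ is the sum of the principal curvatures, positive for small balls. The error is uniform under local $C^3$ bounds on $\partial D$.

To verify (5), use normal coordinates at $q$. The heat kernel measure differs from the Euclidean Gaussian by $O(h)$ in total variation. Write $D$ locally as $\{z_n>\gamma(z')\}$, where $\gamma$ vanishes to first order at $0$. The Gaussian mean of $\gamma$ is $hH+O(h^{3/2})$. The Gaussian density of $z_n$ at $0$ is $(4\pi h)^{-1/2}$. Together these give (5).

Let a smooth function $\varphi$ touch $g$ from below at $y_0$. After subtracting $|y-y_0|^4$ we may assume the contact is strict. Then there are constants $c_h\to0$ such that $\varphi+c_h$ touches $g_h$ from below, on a fixed neighbourhood, at points $y_h\to y_0$.

Put $q_h=(y_h,g_h(y_h))$ and $D_h=\{s>\varphi+c_h\}$. Near $q_h$ we have $\{v_h>0\}\subset D_h$. By Lemma 3.1 and (5),
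$$0=v_h(q_h)\le-\sqrt{h/\pi}\;H_{\partial D_h}(q_h)+O(h).$$
Hence $\{s>\varphi\}$ has $H\le0$ at the contact point. Contact from above gives $H\ge0$ in the same way. So $g$ solves the minimal surface equation in the viscosity sense.

**Step 3: $g$ is smooth.** Since $\partial_s$ is Killing, the area of a graph has the form $\int F(y,Dg)\,dy$. The integrand $F(y,\xi)$ is smooth, with $D^2_\xi F>0$.

Modify $F$ for $|\xi|>L+1$ so that $D_\xi^2F$ is bounded above and below by positive constants and $F$ is independent of $y$ for large $\xi$. A function touching $g$ has gradient at most $L$ at the contact point. So $g$ is also a viscosity solution of the modified Euler–Lagrange equation,
$$a^{ij}(y,Dg)\,g_{ij}+c(y,Dg)=0.$$

On a small ball, let $w$ minimize the modified functional with boundary values $g$. By De Giorgi–Nash and Schauder theory [G], $w$ is smooth inside the ball and continuous up to its boundary.

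Suppose a smooth $\psi$ touches $g-w$ from above at an interior point. Subtracting the equation for $w$ gives, at that point,
$$a^{ij}(y,Dw+D\psi)\,\psi_{ij}+C|D\psi|\ge0,$$
with $C$ locally bounded. Hopf's barrier proof of the strong maximum principle uses only this inequality for test functions. So $g-w$ has no positive maximum. Likewise it has no negative minimum. Hence $g=w$ is smooth, and its graph is minimal.

**Step 4: transversality.** By (4), any local vector field $Y$ with $|Y-\nabla f|\le1/C$ satisfies $Yv_h\ge0$. Its forward flow therefore preserves $A$. If $\nu$ is the unit normal pointing into $A$, then $\langle Y,\nu\rangle\ge0$ for every such $Y$. Hence $\langle\nabla f,\nu\rangle\ge1/C$. ∎

Proposition 3.2 has the following consequence.

> $(*)$ Once a nonconstant trajectory of $-\nabla f$ meets $B$, all its later points lie outside $A$.

## 4. Proof of Theorems A and B

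**Lemma 4.1.** If $|I|<N/2$, then $p_I\notin B$. If $|I|>N/2$, then $p_I\notin A$.

*Proof.* We first show that $p_I\in B$ and $p_{I\cup\{j\}}\in A$ cannot both hold.

If $p_I\in B$, there are points $x^h\to p_I$ with $v_h(x^h)\le0$. By Lemma 2.3, an initial arc of the edge $\Gamma$ then lies in $B$. If $p_{I\cup\{j\}}\in A$, the same argument, after applying $\sigma$, puts a final arc of $\Gamma$ in $A$. Together these contradict $(*)$.

So $p_I\in B$ implies $p_{I\cup\{j\}}\in B\setminus A$. By induction and $W$-invariance, it implies $p_J\notin A$ for every vertex with $|J|>|I|$.

But $p_I\in B$ also implies $p_{I^c}=\sigma p_I\in A$. Hence $|I^c|\le|I|$. This proves the first assertion, and the second follows by applying $\sigma$. ∎

**Finiteness of the symmetry group.** The symmetry group of $\Sigma$ is compact and contains $W$. Its Lie algebra is therefore a $W$-submodule of the space of Killing fields of $M$.

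That space is irreducible. In case (T) it is $\mathbb R^N$ with the signed permutation action. In case (S) it is the second exterior power of the standard representation of $S_N$ [FH, Proposition 3.12].

By Lemma 4.1, $\Sigma\neq M$. Since $\Sigma$ is also nonempty, it is not preserved by all Killing fields. So the Lie algebra is zero and the group is finite.

**Odd $N=2m+1$.** By Lemma 4.1, $\Sigma$ contains no vertex. By Proposition 3.2 it is a smooth closed embedded minimal hypersurface.

Every nonconstant trajectory of $-\nabla f$ joins two vertices. By Lemma 4.1 and $(*)$, it meets $\Sigma$ exactly when it runs from a vertex with $f>0$ to one with $f<0$. It then meets $\Sigma$ once, transversally. The same is true of $\{f=0\}$. Sliding along trajectories gives an isotopy from $\{f=0\}$ to $\Sigma$. It extends to an ambient isotopy carrying $\{f\ge0\}$ to $A$.

In case (T), $-f$ is a Morse function of index $|I|$ at $p_I$. The closure of the descending cell of $p_I$ is the coordinate torus in the directions $I$. So $A$ deformation retracts onto the union of the coordinate $m$-tori.

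In case (S), let $a>b$ be the two coordinate values of $p_I$. The tangent space at $p_I$ consists of the vectors $w$ with $\sum_Iw_i=\sum_{I^c}w_i=0$. The Hessian of $f$ there is
$$3(a-b)\Big(\sum_Iw_i^2-\sum_{I^c}w_i^2\Big).$$
So $-f$ is a Morse function of index $|I|-1$ at $p_I$.

Thus $A$ has $\binom Nr$ handles of index $r-1$ for $1\le r\le m$. The sphere $S^{2m-1}$ is obtained from $A$ by attaching handles of index at least $m$. It follows that the reduced homology of $A$ is free and concentrated in degree $m-1$. Its rank is $\binom{2m}m$, because the Euler characteristic of $A$ is
$$\sum_{r=1}^m(-1)^{r-1}\binom{2m+1}r=1+(-1)^{m-1}\binom{2m}m.$$
Mayer–Vietoris gives $\tilde H_j(\Sigma)\cong\tilde H_j(A)\oplus\tilde H_j(B)$ for $j<2m-2$. So $\Sigma$ is connected and has the stated homology.

**Even $N$.** By Lemma 4.1 and Proposition 3.2, $\Sigma$ is smooth and minimal away from the $\binom N{N/2}$ vertices with $|I|=N/2$.

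For such a vertex, $\sigma p_I$ lies in the $W$-orbit of $p_I$. So $p_I\in A'\cap\sigma A'$ whenever $A'$ is $W$-invariant and $A'\cup\sigma A'=M$.

Under the stabilizer of $p_I$ in $W$, the space $T_{p_I}M$ is a sum of two irreducible representations. Each has dimension $N/2-1\ge2$ in case (S), and $N/2\ge2$ in case (T). Hence there is no invariant line. A $W$-invariant set through $p_I$ therefore cannot be a $C^1$ hypersurface there, since its normal line would be invariant.

This completes the proof of Theorems A and B. ∎

**Remark 4.2.** After rescaling, the P-hypersurface in $\mathbb R^4$ of [CH, Theorem 1.1] is $W$-invariant. Its spine contains the vertex $(1,1,-1,-1)$ of the cube used there. By the argument just given, it is singular at that point, although [CH] describes it as analytic.

The two sides also cannot retract onto one-dimensional grids when $N\ge4$, as [CH] expected. If they did, every degree-two cohomology class of $T^N$ would vanish on each side. The product of any two such classes would then vanish, which is false. In dimension $2m+1$ the grids must be replaced by the $m$-dimensional skeleta of Theorem B.

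## 5. Proof of Theorem C

We use standard facts about sets of finite perimeter [M]. Write $S=S^{d-1}$ and $G_0=\ker\chi$, and fix $\tau\in G\setminus G_0$.

The union of the $G_0$-translates of a polyhedral fundamental domain of $G$ is $\chi$-odd and has finite perimeter. By compactness, a $\chi$-odd set $E$ of least perimeter exists. Put $u=1_E$.

Let $\rho_1,\dots,\rho_{2q}$ be the positive and negative parts of the components of $U$. Then
$$\sum\rho_\alpha^2=1,\qquad\sum|\nabla\rho_\alpha|^2=|\nabla U|^2\quad\text{a.e.}$$

**Step 1: $E$ minimizes locally among all competitors.** Fix $\alpha$ and $\varepsilon>0$, and let $\Omega=\{\rho_\alpha>\varepsilon\}$. This set is $G_0$-invariant, and $\Omega$ and $\tau\Omega$ have disjoint closures. We claim that
$$|D(u+\varphi)|(S)\ge\operatorname{Per}(E)\quad\text{for all }\varphi\in BV(S)\text{ vanishing outside }\Omega.\tag{6}$$

Suppose (6) fails. Truncate $u+\varphi$ to take values in $[0,1]$, and average it over $G_0$. Neither operation increases total variation. By the coarea formula, some superlevel set $F$ has $\operatorname{Per}(F)<\operatorname{Per}(E)$. This set is $G_0$-invariant and agrees with $E$ outside $\Omega$.

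Let $F'$ agree with $(\tau F)^c$ on $\tau\Omega$ and with $F$ elsewhere. Then $F'$ is $\chi$-odd. The two modifications of $E$ have disjoint supports, so
$$\operatorname{Per}(F')-\operatorname{Per}(E)=2\big(\operatorname{Per}(F)-\operatorname{Per}(E)\big)<0.$$
This contradicts the choice of $E$ and proves (6).

**Step 2: local calibrations.** Let $\mu=\mathrm{vol}+|Du|$, and let
$$\mathcal F=\{\psi_0+\psi_1u:\ \psi_0,\psi_1\text{ Lipschitz on }S\}.$$
For $\varphi\in\mathcal F$, the measure $D\varphi$ has a density in $L^1(\mu;TS)$. The norm of this density is the total variation of $\varphi$.

Apply (6) to $(\rho_\alpha-\varepsilon)_+^2\varphi$ and let $\varepsilon\to0$. This shows that the distance in $L^1(\mu;TS)$ from $Du$ to the subspace $\{D(\rho_\alpha^2\varphi):\varphi\in\mathcal F\}$ equals $\operatorname{Per}(E)$.

By the Hahn–Banach theorem there is $\xi_\alpha\in L^\infty(\mu;TS)$ with
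$$|\xi_\alpha|\le1,\qquad\int\xi_\alpha\cdot Du=\operatorname{Per}(E),\qquad\int\xi_\alpha\cdot D(\rho_\alpha^2\varphi)=0\quad(\varphi\in\mathcal F).\tag{7}$$
The first two conditions force $\xi_\alpha=Du/|Du|$ at $|Du|$-almost every point.

**Step 3: patching.** Define
$$\xi=\sum_\alpha\rho_\alpha^2\,\xi_\alpha,\qquad b=\sum_\alpha\xi_\alpha\cdot\nabla(\rho_\alpha^2).$$
Summing the last identity of (7) over $\alpha$ gives
$$\int\xi\cdot D\varphi+\int b\varphi\,d\mathrm{vol}=0\qquad(\varphi\in\mathcal F).$$
Take first $\varphi$ smooth and then $\varphi=u$. We obtain
$$\operatorname{div}_S\xi=b,\qquad\operatorname{Per}(E)=-\int_Eb.\tag{8}$$

We have $\sum\nabla(\rho_\alpha^2)=0$ and $\sum\rho_\alpha^2|\xi_\alpha-\xi|^2\le1-|\xi|^2$. By Cauchy–Schwarz,
$$|b|=2\Big|\sum_\alpha\rho_\alpha(\xi_\alpha-\xi)\cdot\nabla\rho_\alpha\Big|\le2|\nabla U|\sqrt{1-|\xi|^2}\le(d-1)\sqrt{1-|\xi|^2}.\tag{9}$$
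So $\xi$ is shorter than a unit vector wherever its divergence is nonzero. This leaves room for a radial correction.

**Step 4: calibrating the cone.** For $r>0$ and $x\in S$, put
$$\zeta(rx)=\xi(x)-\frac{b(x)}{d-1}\,x.$$
By (9), $|\zeta|\le1$. By (8), $\operatorname{div}\zeta=r^{-1}(\operatorname{div}_S\xi-b)=0$ distributionally away from the origin. Since $\zeta$ is bounded, this also holds across the origin.

Let $\mathbf C$ be the cone over $E$, and let $F\triangle\mathbf C\Subset B_1$. Take a radial function $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ near $\overline{F\triangle\mathbf C}$.

Test $\operatorname{div}\zeta=0$ against $\eta$ times a mollification of $1_F$, and pass to the limit. Using (8),
$$\operatorname{Per}(F;B_1)\ge-\int_F\zeta\cdot\nabla\eta=-\int_{\mathbf C}\zeta\cdot\nabla\eta=\operatorname{Per}(E)\int_0^1\eta(r)\,r^{d-2}\,dr.$$
As $\eta\uparrow1$, the right side tends to $\operatorname{Per}(\mathbf C;B_1)$. By scaling, $\mathbf C$ minimizes perimeter in every ball. ∎

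## 6. Proof of Theorem D

### Density

Let $d=2k\ge6$ and $m=\lfloor d/5\rfloor$. Let $G$ be generated by the scalar $e^{i\pi/m}$ acting on $\mathbb C^k$, with $\chi(e^{i\pi/m})=-1$. Take
$$U(z)=z^{\otimes m}\in(\mathbb C^k)^{\otimes m}.$$
Then $|U|=1$ on $S$ and $U(e^{i\pi/m}z)=-U(z)$.

The squared derivative of $U$ is $m^2$ in the direction $iz$. It is $m$ in each of the $d-2$ unit directions orthogonal to $z$ and $iz$. Hence
$$|\nabla U|^2=m(m+d-2)\le\frac{6d^2}{25}-\frac{2d}5=\frac{(d-1)^2}4-\frac{(d-5)^2}{100}.$$
By Theorem C, the cone over a least-perimeter $\chi$-odd set $E$ is minimizing.

The flow $z\mapsto e^{it}z$ is isometric and has unit speed. So $|E\triangle e^{it}E|\le t\operatorname{Per}(E)$ for $t>0$. At $t=\pi/m$ the left side is $|S^{d-1}|$. Thus
$$\operatorname{Per}(E)\ge\frac m\pi\,|S^{d-1}|.$$
The density of the cone is $\operatorname{Per}(E)/|S^{d-2}|$, which gives the lower bound.

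For the upper bound, take any minimizing cone with link $E$, and compare it with the sets obtained by adding or removing $B_1$. This gives $\operatorname{Per}(E)/(d-1)\le\frac12|S^{d-1}|$.

Finally, $|S^{d-1}|/|S^{d-2}|\sim\sqrt{2\pi/d}$. Taking products with a line gives $\Theta_{d+1}\ge\Theta_d$, which covers odd $d$. This proves part 2.

### Finite symmetry group

Fix $m\ge3$. Let $\mathbb T^k$ be the group of diagonal unitary matrices, and let $\mu_m^k\subset\mathbb T^k$ be the subgroup whose entries are $m$th roots of unity.

Let $\mathcal C(m,k)$ be the set of perimeter-minimizing cones $\mathbf C\subset\mathbb C^k$ such that

- $\mathbf C$ is $\mu_m^k$-invariant, and
- $\tau\mathbf C=\mathbf C^c$ for some $\tau\in\mathbb T^k$.

**Step 1: $\mathcal C(m,k)$ is nonempty for $k=m^2+2$.** Let $G$ be generated by $\mu_m^k$ and $e^{i\pi/m}$, with $\ker\chi=\mu_m^k$. Take
$$U(z)=\big(z_j^m/|z_j|^{m-1}\big)_{j=1}^k.$$
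This map is Lipschitz and homogeneous of degree one. It satisfies $|U(z)|=|z|$ and $U\circ g=\chi(g)U$.

Its Euclidean derivative has squared norm $k(m^2+1)$, of which the radial direction contributes $1$. So on the sphere
$$|\nabla U|^2=k(m^2+1)-1=k^2-k-1<\frac{(2k-1)^2}{4}.$$
Theorem C now gives an element of $\mathcal C(m,k)$.

From here on, let $k=k(m)\le m^2+2$ be the least positive integer with $\mathcal C(m,k)\ne\emptyset$. Fix $\mathbf C\in\mathcal C(m,k)$.

**Step 2: no nontrivial one-parameter subgroup of $\mathbb T^k$ preserves $\mathbf C$.** We use Federer's dimension reduction. Suppose $R_t=\operatorname{diag}(e^{ia_jt})$ preserves $\mathbf C$, with $a_1\ne0$, say. After replacing $\tau$ by a suitable $R_t\tau$, we may assume $\tau e_1=e_1$.

Let $\mathbf C'$ be a subsequential limit of $\lambda(\mathbf C-e_1)$ as $\lambda\to\infty$. It is a minimizing cone. It is invariant under $1\times\mu_m^{k-1}$ and satisfies $\tau\mathbf C'=(\mathbf C')^c$.

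Since $\mathbf C$ is a cone, $\mathbf C'$ is invariant under translations along $e_1$. Moreover, $\lambda(\mathbf C-e_1)$ is invariant under the maps
$$z\mapsto R_{t/\lambda}z+\lambda(R_{t/\lambda}e_1-e_1).$$
These converge to the translation by $ia_1te_1$. So $\mathbf C'$ is also invariant under translations along $ie_1$.

Hence $\mathbf C'=\mathbb C\times\mathbf C''$, where $k\geq2$ and $\mathbf C''\in\mathcal C(m,k-1)$. This contradicts the choice of $k$.

**Step 3: $\partial\mathbf C$ has finitely many linear symmetries.** Let $\mathfrak g\subset\mathfrak{so}(2k)$ be the Lie algebra of the compact group of linear symmetries of $\partial\mathbf C$. The identity component of this group preserves each component of the complement of $\partial\mathbf C$, so it preserves $\mathbf C$. By Step 2, $\mathfrak g\cap\mathfrak t=0$, where $\mathfrak t$ is the Lie algebra of $\mathbb T^k$.

The roots of $\mathfrak{so}(2k)$ are $\pm\epsilon_i\pm\epsilon_j$ with $i<j$. Since $m\ge3$, they restrict to distinct nontrivial characters of $\mu_m^k$. The space $\mathfrak g\otimes\mathbb C$ is $\mu_m^k$-invariant and meets $\mathfrak t\otimes\mathbb C$ trivially. It is therefore a sum of root spaces.

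If it contained one root space, it would contain the opposite one by complex conjugation. It would then contain their bracket, which is a nonzero subspace of $\mathfrak t\otimes\mathbb C$. Hence $\mathfrak g=0$.

**Step 4: every symmetry of $\partial\mathbf C$ is linear.** The points about which $\partial\mathbf C$ is a cone form a linear subspace $\Lambda$. The set $\partial\mathbf C$ is invariant under translations along $\Lambda$.

The subspace $\Lambda$ is $\mu_m^k$-invariant. If it were nonzero, it would contain some coordinate line $\mathbb Ce_j$. All rotations of that line would then preserve $\partial\mathbf C$, contradicting Step 3. So $\Lambda=0$, and every symmetry fixes the origin.

Thus $\partial\mathbf C\subset\mathbb R^{2k(m)}$ has finite symmetry group.

**Step 5: the dimensions.** For $m=3$ we have $2k(3)\le22$. Also $2k(m)\ge8$ for every $m$, because minimizing cones in lower dimensions are half-spaces.

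Finally, $k(m)\to\infty$ as $m\to\infty$. Otherwise $k(m)=k$ for some fixed $k$ along a subsequence. By compactness, the corresponding cones subconverge in $L^1_{\rm loc}$, and so do the elements $\tau\in\mathbb T^k$. The limit set is $\mathbb T^k$-invariant, yet an element of $\mathbb T^k$ maps it to its complement. This is impossible. So infinitely many dimensions occur, and part 1 is proved. ∎

**Corollary 6.1.** In each dimension $d=2k(m)$ there is a smooth, properly embedded, area-minimizing hypersurface of $\mathbb R^d$ with finite symmetry group.

*Proof.* By Wang [W], every area-minimizing hypercone is the blow-down limit of a smooth, properly embedded, area-minimizing hypersurface. Apply this to $\partial\mathbf C$.

The linear part of any symmetry of the resulting hypersurface preserves $\partial\mathbf C$. So only finitely many linear parts occur. A nontrivial translational symmetry would make $\partial\mathbf C$ invariant along a line, contradicting Step 4. ∎
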